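\documentclass[leqno,11pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\tV}{{\widetilde{V}}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\OGr}{OGr}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Har}{Har}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}
\title{Key varieties, complete intersections and Hartshorne's conjecture}
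\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that a nonsingular arithmetically Cohen--Macaulay variety of codimension $c$ whose ideal is generated in a single degree is a complete intersection once its dimension is at least $10^6c$. This is the linear growth that Hartshorne predicted, with no restriction on the number or the degree of the equations. For equations of arbitrary degrees $d_1\le d_2\le\cdots$ the bound is $10^6c\,d_c/d_1$. The result applies to weighted gradings, and so bounds the dimension of the orbifolds that any Gorenstein format other than a complete intersection can produce.
\end{abstract}
\maketitle

\section{The equations of varieties of small codimension}
Throughout, $X\subset\PP^{n+c}$ is a nonsingular irreducible complex variety of dimension $n$ and codimension $c\ge1$. Its homogeneous coordinate ring is $A=R/I$, and $f_1,\dots,f_m$ are minimal generators of $I$, of degrees $d_1\le\cdots\le d_m$. We write $p$ for the length of the minimal free resolution of $A$ over $R$. Thus $p\ge c$, with equality when $X$ is \emph{arithmetically Cohen--Macaulay}.

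Brown, Kasprzyk and Zhu~\cite{BKZ}, following Corti and Reid~\cite{CR}, construct canonical and Calabi--Yau threefolds by pulling back the equations of a Gorenstein key variety. The larger the codimension of its singular locus, the more use a key variety is. Their two basic examples are the cones over $\Gr(2,5)\subset\PP^9$ and $\OGr(5,10)\subset\PP^{15}$, and both have $n=2c$. Hartshorne~\cite{H} conjectured that one can do no better: if $n>2c$ then $X$ is a complete intersection.

For arithmetically Cohen--Macaulay varieties, the conjecture follows in codimensions two and three from the structure theorems of Hilbert--Burch and Buchsbaum--Eisenbud~\cite{BE}, together with the Barth--Larsen theorem. In arbitrary codimension, the classical results restrict either the number of equations or their degrees. Faltings~\cite{F} treats varieties cut out by at most $(n+c)/2$ equations, Bertram, Ein and Lazarsfeld~\cite{BEL} allow equations of degree at most $(n+c)/2c$, and Ionescu and Russo~\cite{IR} prove the conjecture for varieties cut out by quadrics. See~\cite{ESS,deg} for recent results in terms of the degree of $X$.

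Degree bounds sit badly with the method of~\cite{BKZ}, since pulling back multiplies all the degrees. The ratios of the degrees do not change, and we show that a single ratio is enough.

\begin{thm}\label{thm!main}
If $X$ is arithmetically Cohen--Macaulay and
\[
n\ \ge\ 10^6\,\frac{d_c}{d_1}\,c,
\]
then $X$ is a complete intersection. In particular, if $I$ is generated in a single degree then $n\ge10^6c$ suffices.
\end{thm}

The two Grassmannians above, and all their pullbacks, have $d_c=d_1$. Theorem~\ref{thm!main} falls short of Hartshorne's conjecture for arithmetically Cohen--Macaulay varieties in two ways: the constant is $10^6$ rather than $2$, and we have not been able to remove the factor $d_c/d_1$. It follows from a statement that assumes nothing about the degrees, and does not need $A$ to be Cohen--Macaulay.

\begin{thm}\label{thm!indep}
Let $\rho\ge1$ be a real number with $n\ge10^6\rho p$. Then the generators $f_i$ of degree at most $\rho d_1$ have linearly independent differentials at every point of $X$.
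\end{thm}

In the language of formats, which we recall in~\S\ref{sec!formats}, we obtain:

\begin{cor}\label{cor!format}
Let $\tV$ be the key variety of a Gorenstein format of codimension $c$, with equations of degrees $d_1\le\cdots\le d_m$, and suppose that $m>c$. Then $\Sing\tV$ has codimension less than $1+10^6c\,d_c/d_1$ in $\tV$, and every quasismooth variety in this format has dimension less than $10^6c\,d_c/d_1$.
\end{cor}

The proof compares the degrees $d_i$ with the positivity of the normal bundle $N$. By Barth's theorem the Chern roots of $N$ may be regarded as complex numbers, and we let $a$ be the least of their absolute values. In~\S\ref{sec!pos} we show that $a$ measures the positivity of $N$ up to absolute constants. On one side, tensor products of exterior powers of $N^*$ satisfy a vanishing theorem after twisting by a fixed fraction of $a$ for each factor $N^*$. On the other, $N$ has a quotient smaller than $\cO(26a)$ on some variety of large dimension. In~\S\ref{sec!model} we approximate $N^*$ by a short complex of sums of line bundles, and this turns both facts into statements about the equations.

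The main analytic input is Chen's numerical criterion for Donaldson's J-equation, a form of a conjecture of Lejmi and Sz\'ekelyhidi; see also Datar--Pingali~\cite{DP} and Song~\cite{S}. We use it as follows, taking the function $f$ of Chen's statement to be a non-negative constant.

\begin{thm}[{\cite[Theorem~1.11]{C}}]\label{thm!chen}
Let $P$ be a compact complex manifold with K\"ahler forms $\omega_0$ and $\chi$, and let $b'<b$ be positive numbers. Suppose that every irreducible subvariety $V\subseteq P$ of dimension $v\ge1$ satisfies
\[
v\int_V\chi\wedge\omega_0^{v-1}\le b'\int_V\omega_0^v.
\]
Then there is a K\"ahler form $\omega$ in the class of $\omega_0$ with $\tr_\omega\chi\le b$ everywhere.
\end{thm}

\section{Formats and the conormal bundle}
\subsection{From key varieties to nonsingular varieties}\label{sec!formats}
A \emph{Gorenstein format}~\cite[Definition~2.1]{BKZ} consists of a Gorenstein affine variety $\tV\subset\C^r$ of codimension $c$, positive weights on $\C^r$ for which $\tV$ is homogeneous, and the graded minimal free resolution of $\cO_{\tV}$. If $\phi$ is a graded map from an affine space to $\C^r$ and $\phi^{-1}(\tV)$ has codimension $c$, then the resolution pulls back to the minimal free resolution of $\phi^{-1}(\tV)$~\cite[Proposition~2.2]{BKZ}. The varieties in the format are the projectivisations of these \emph{regular pullbacks}.

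\begin{proof}[Proof of Corollary~\ref{cor!format}, assuming Theorem~\ref{thm!main}]
Since $m>c$, the origin is a singular point of $\tV$. Let $e$ be the codimension of $\Sing\tV$ in $\tV$; we may assume that $e\ge2$. Define $\phi\colon\C^{e+c}\to\C^r$ by general forms whose degrees are the weights. At any $x\ne0$, evaluation is a surjective linear map from the space of such $\phi$ to $\C^r$. So, away from the origin, the preimage of $\tV\setminus\Sing\tV$ is nonsingular of codimension $c$. Likewise the preimage of $\Sing\tV$ is finite, and being a cone it is just the origin. Thus $\phi^{-1}(\tV)$ is a regular pullback, and is the cone over a nonsingular arithmetically Cohen--Macaulay variety of dimension $e-1$, which is connected. This variety has $m>c$ equations, of degrees $d_i$, so $e-1<10^6c\,d_c/d_1$.

For any regular pullback $\psi^{-1}(\tV)$, the Jacobian matrix has rank less than $c$ along $\psi^{-1}(\Sing\tV)$. This locus has a component through the origin of codimension at most $e$ in $\psi^{-1}(\tV)$. So a quasismooth variety in the format has dimension at most $e-1$.
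\end{proof}

The argument uses only that $\tV$ is Cohen--Macaulay. Since $e$ does not depend on the weights, one may compute $d_c/d_1$ using whichever positive grading of $\tV$ makes it smallest.

\begin{eg}\label{eg!pf}
Let $X=\Gr(2,5)$. Restricted to $X$, the resolution of $I$ is a skew $5\times5$ matrix of rank two, with cokernel $N^*$ and kernel $\bigwedge^2N^*$. Each of the five Pfaffians is a quadric of rank six that is singular along some $\PP^3\subset X$. So the conclusion of Theorem~\ref{thm!indep} can fail when $n=2c$, even for a single equation.
\end{eg}

\subsection{A finite model of the conormal bundle}\label{sec!model}
As in Example~\ref{eg!pf}, the resolution of $I$ always restricts to a complex on $X$ with homology sheaves $N^*,\bigwedge^2N^*,\dots$. The cotangent complex of $A$ over $R$ has only the homology sheaf $N^*$, but it is unbounded unless $X$ is a complete intersection. We need something between the two: a short complex whose unwanted homology is very negative.

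\begin{prop}\label{prop!model}
For each integer $k\ge2$ there is a minimal complex $C$ of finitely generated graded free $A$-modules with the following properties.
\begin{enumerate}
\item $C_i=0$ unless $1\le i<k(p+1)$, and every $C_i$ is generated in degrees $\ge d_1$.
\item $H_1(C)=I/I^2$, and $C_1$ has a basis $e_1,\dots,e_m$ that maps to $f_1,\dots,f_m$.
\item On $X$, the homology sheaves of $C$ are $\cH_1=N^*$ and $\cH_{w+k-1}$ for $w\ge k$. The latter is a direct summand of a sum of bundles
\[
\textstyle\bigwedge^{j_1}N^*\otimes\cdots\otimes\bigwedge^{j_k}N^*,\qquad 1\le j_l\le c,\quad j_1+\cdots+j_k=w.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $\cR\to A$ be a graded Tate resolution: a free graded-commutative differential $R$-algebra with $\cR_0=R$ and finitely many generators in each positive homological degree. The differential $\cR_1\to\cR_0$ vanishes modulo $I$, so $Q=\cR_{\ge1}\otimes_RA$ is a commutative differential graded $A$-algebra without unit. The homology of $Q\otimes_A\C$ is $T=\Tor^R_{\ge1}(A,\C)$, which lies in homological degrees $1,\dots,p$ and internal degrees $\ge d_1$. Since $X$ is locally a complete intersection, the homology algebra of $Q$ on $X$ is $\bigwedge^{\ge1}N^*$.

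We recall the Harrison complex $\Har(Q)=\bigoplus_{l\ge1}\Har_l(Q)$; see~\cite{Q} and~\cite[\S13.1]{LV}. It is the quotient of the bar complex by the shuffle products, shifted so that $\Har_1(Q)=Q$. In characteristic zero, $\Har_l(Q)$ is a functorial direct summand of $Q^{\otimes l}$, with homological degrees raised by $l-1$. The differential is the sum of the internal differential and a map $\Har_l\to\Har_{l-1}$ induced by multiplication. For the augmentation ideal of a free graded-commutative algebra, the homology is the module of generators, in length $l=1$.

The truncation $C'=\bigoplus_{l\le k}\Har_l(Q)$ is a subcomplex. It is the direct sum of a minimal complex $C$ and a split exact complex. Now $C\otimes_A\C$ is a subquotient of $\bigoplus_{l\le k}T^{\otimes l}$, with the $l$th term raised by $l-1$, and this gives~(1). The terms with $l\ge2$ start in homological degree three. So $H_1(C)=H_1(Q)=I/I^2$, and~(2) follows by minimality.

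For~(3), filter $C'$ on $X$ by length. The homology sheaves of $Q$ are locally free, so the first page of the spectral sequence is $\bigoplus_{l\le k}\Har_l(\bigwedge^{\ge1}N^*)$ with the Harrison differential. The second page therefore consists of $N^*$ in length one and the kernel of the differential in length $k$. The part of this kernel that has total degree $w\ge k$ in $N^*$ lies in homological degree $w+k-1\ge3$, so there are no further differentials. This part is the bundle associated to a $\mathrm{GL}_c$-subrepresentation of a sum of products of $k$ exterior powers, and so is a direct summand.
\end{proof}

\section{Positivity of the normal bundle}\label{sec!pos}
\subsection{Chern roots and slopes}
In this section we assume that $n\ge3c$, and write $h$ for the hyperplane class and its pullbacks. Barth's theorem~\cite{B} says that $H^i(\PP^{n+c},\Q)\to H^i(X,\Q)$ is an isomorphism for $i\le n-c$. So
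\[
c(N)=\prod_{i=1}^c(1+\alpha_ih)\qquad\text{for some }\alpha_1,\dots,\alpha_c\in\C.
\]
The self-intersection formula gives $\prod\alpha_i=\deg X$. We number the roots so that
\[
a:=|\alpha_1|=\min_i|\alpha_i|>0.
\]
For a complete intersection the $\alpha_i$ are the degrees of the equations, and $a=d_1$.

Let $P\to X$ be the bundle of one-dimensional quotients of $N$, with tautological class $\xi$. It has dimension $n+c-1$. The class $\xi$ is very ample, because $N(-1)$ is globally generated, and
\begin{equation}\label{eq!rel}
\prod_{i=1}^c(\xi-\alpha_ih)=0\quad\text{in }H^{2c}(P,\C).
\end{equation}
Let $\eta$ be the pullback of the Fubini--Study form in the class $h$.

For an irreducible subvariety $V\subseteq P$ of dimension $v\ge1$ and a real number $s>0$, define the \emph{slope}
\[
\mu_s(V)=v\,\frac{sh\cdot(\xi+sh)^{v-1}\cdot V}{(\xi+sh)^v\cdot V}.
\]

\begin{lem}\label{lem!metric}
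If $\mu_s(V)\le b$ for every $V$, then the class $\xi+sh$ contains a K\"ahler form $\omega$ with $\tr_\omega(s\eta)\le b+1$.
\end{lem}

\begin{proof}
Choose any K\"ahler form $\omega_0$ in this class, and apply Theorem~\ref{thm!chen} to $\chi=s\eta+\omega_0/(2\dim P)$ with the constants $b+\frac12$ and $b+1$.
\end{proof}

To estimate slopes, set $u_j=\xi^{v-j}h^j\cdot V$ for $0\le j\le v$. Put $q_j=u_j/u_{j-1}$ when $1\le j\le v$ and $u_j>0$, and $q_j=0$ for all other $j\ge1$. The Khovanskii--Teissier inequalities~\cite[\S1.6]{L} say that $q_1\ge q_2\ge\cdots$. With $w_j=\binom vjs^ju_j$ we have
\[
\mu_s(V)=\frac{\sum jw_j}{\sum w_j}\qquad\text{and}\qquad jw_j=(v-j+1)sq_jw_{j-1}.
\]
Separating the terms with $j\le\ell$ from the rest gives
\begin{equation}\label{eq!slope}
\mu_s(V)\le\ell+vsq_\ell\qquad\text{for every }\ell\ge1.
\end{equation}

\begin{lem}\label{lem!upper}
Every $V$ has $q_{2c}<5/a$. Consequently $\mu_s(V)\le2c+5(n+c)s/a$.
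\end{lem}

\begin{proof}
We may assume that $q=q_{2c}$ is positive, so that $v\ge2c$ and $0<u_j\le q^{j-2c}u_{2c}$ for $j\le2c$. Define a linear functional on polynomials of degree at most $2c$ by $\lambda(y^j)=u_j$, and set $\beta_i=1/\alpha_i$. By~\eqref{eq!rel}, $\lambda$ vanishes on multiples of $\prod(y-\beta_i)$. Modulo this polynomial, Newton's interpolation formula reads
\[
y^{2c}\equiv\sum_{j=0}^{c-1}\sigma_{2c-j}(\beta_1,\dots,\beta_{j+1})\prod_{i=1}^j(y-\beta_i),
\]
where the complete symmetric polynomial $\sigma_{2c-j}$ is a sum of $\binom{2c}j$ monomials. Apply $\lambda$, use $|\beta_i|\le1/a$, and divide by $u_{2c}$. With $\theta=1/(aq)$, the result is
\[
1\le\sum_{j=0}^{c-1}\binom{2c}j\theta^{2c-j}(1+\theta)^j\le\bigl(4\theta(1+\theta)\bigr)^c.
\]
Hence $\theta>1/5$. The second statement follows from~\eqref{eq!slope}.
\end{proof}

The root $\alpha_1$ also forces some slope to be large.

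\begin{lem}\label{lem!lower}
If $n\ge10^6c$ then some $V$ has $\mu_a(V)>n/6$.
\end{lem}

\begin{proof}
If not, Lemma~\ref{lem!metric} gives a K\"ahler form $\omega$ in the class $\xi+ah$ with $\tr_\omega(a\eta)\le n/6+1$. Let $u$ be the harmonic representative of the class $\prod_{i\ge2}(\xi-\alpha_ih)$. It is nonzero, since the class is nonzero on the fibres of $P\to X$. Its degree is $2c-2=\dim P-j$, where $j=n-c+1$.

By~\eqref{eq!rel}, the harmonic form $\omega^j\wedge u$ is cohomologous to $(\alpha_1+a)^j\eta^j\wedge u$. Harmonic forms minimise the $L^2$ norm, so
\[
\|\omega^j\wedge u\|\le2^j\,\|(a\eta)^j\wedge u\|.
\]
Diagonalising $a\eta\ge0$ with respect to $\omega$ shows that wedge product with $a\eta$ has pointwise operator norm at most $\tr_\omega(a\eta)$. On the other hand, $\omega^j$ multiplies the norm of a Lefschetz component $\omega^r\wedge(\text{primitive})$ of $u$ by $(r+j)!/r!\ge j!$, and it keeps these components orthogonal. Thus $j!\le(n/3+2)^j$. Since $j!\ge(j/2.72)^j$, we get $n-c+1\le2.72\,(n/3+2)$, which is false.
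\end{proof}

\subsection{A vanishing theorem}
The next result extends the vanishing theorem of Le Potier and Sommese, in the form given by Ein and Lazarsfeld~\cite{EL}; see~\cite[\S7.3]{L}. The reduction to a fibre product is theirs. The new feature is that Lemma~\ref{lem!upper} allows a positive twist.

\begin{thm}\label{thm!van}
Let $s>0$ be rational and set $B=2c+1+5(n+c)s/a$. Let $\phi\colon Y\to X$ be a morphism from a nonsingular projective variety of dimension $y$. Choose $1\le j_1,\dots,j_k\le c$ with sum $w$, and let $M$ be a line bundle on $Y$ such that $wsh-M$ is nef and big. Then
\[
\textstyle H^i\bigl(Y,\ \phi^*(\bigwedge^{j_1}N^*\otimes\cdots\otimes\bigwedge^{j_k}N^*)\otimes M\bigr)=0\qquad\text{for }i<y+w-kc-2B.
\]
\end{thm}

\begin{proof}
We first reduce to the case that $wsh-M$ is ample, by Kawamata's method. Blowing up $Y$ does not change the cohomology of a vector bundle. So we may assume that $wsh-M-E$ is ample for an effective $\Q$-divisor $E$ with simple normal crossing support and coefficients less than one. There is a finite cover $\pi\colon Y'\to Y$, with $Y'$ nonsingular, on which $\pi^*E$ is integral~\cite[Proposition~4.1.12]{L}. The trace of a section of $\cO(\pi^*E)$ has poles of order less than one, so is regular. Hence $\cO_Y$ is a direct summand of $\pi_*\cO(\pi^*E)$, and we may replace $Y,M$ by $Y',\pi^*(M+E)$.

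Now let $\gamma$ be a K\"ahler form in the class $wsh-M$. By Lemmas~\ref{lem!metric} and~\ref{lem!upper}, there is a K\"ahler form $\omega$ on $P$ in the class $\xi+sh$ with $\tr_\omega(s\eta)\le B$. Let $W$ be the fibre product over $Y$ of $k$ copies of $P\times_XY$, and let $\omega_l$ and $\xi_l$ be the pullbacks from the $l$th copy of $P$. Then
\[
\omega_W=\gamma+\sum_lj_l\omega_l
\]
is a K\"ahler form on $W$. The line bundle $\cL=\cO(\sum j_l\xi_l)\otimes M^{-1}$ has a Hermitian metric with curvature form $\Theta=\omega_W-2ws\eta$.

We claim that $\tr_{\omega_W}(ws\eta)\le B$. For $0<\delta<1$, the form $g_l=(1-\delta)\omega_l+\delta\omega_W/w$ is positive definite and dominates $(1-\delta)\omega_l$. Since both $\omega_l$ and $\eta$ are pulled back by the same map $W\to P$, we have $\tr_{g_l}(s\eta)\le B/(1-\delta)$. The function $g\mapsto\tr_g(s\eta)$ is convex and decreasing on positive definite forms, and $\sum(j_l/w)g_l\le\omega_W/w$. Letting $\delta\to0$ proves the claim.

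So $\Theta$ has eigenvalues $1-2\epsilon_i$ with respect to $\omega_W$, where $\epsilon_i\ge0$ and $\sum\epsilon_i\le B$. In a diagonalising frame, the curvature operator $[\Theta,\Lambda]$ multiplies the $(r,q)$-form $dz_J\wedge d\bar z_{J'}$ by
\[
r+q-\dim W-2\Bigl(\sum_{i\in J}\epsilon_i+\sum_{i\in J'}\epsilon_i-\sum_i\epsilon_i\Bigr)\ \ge\ r+q-\dim W-2B.
\]
By the Bochner--Kodaira--Nakano identity~\cite[Chapter~VII]{D}, $H^q(W,\Omega_W^r\otimes\cL)=0$ whenever $r+q>\dim W+2B$.

Take $r=y+w-k$. For $j\ge1$, Bott's formula says that the relative sheaf $\Omega^i_{P/X}(j\xi)$ has no higher direct images, and that its direct image is zero for $i\ge j$ and is $\bigwedge^jN$ for $i=j-1$. Filter $\Omega_W^r$ by the degree of forms along $Y$. Only the term of degree $y$ along $Y$ and $j_l-1$ along the $l$th factor contributes, so
\[
\textstyle H^q(W,\Omega_W^r\otimes\cL)=H^q\bigl(Y,\ K_Y\otimes\phi^*(\bigwedge^{j_1}N\otimes\cdots\otimes\bigwedge^{j_k}N)\otimes M^{-1}\bigr).
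\]
As $\dim W=y+k(c-1)$, this vanishes for $q>kc-w+2B$. Serre duality finishes the proof.
\end{proof}

\subsection{A small quotient of the normal bundle}
We now turn Lemma~\ref{lem!lower} into a section of the conormal bundle.

\begin{prop}\label{prop!section}
Suppose that $n\ge10^6c$. There exist a nonsingular projective variety $Y$ with $\dim Y\ge0.041\,n$, a morphism $\phi\colon Y\to X$, a line bundle $M$ on $Y$ and a rational number $t<26a$ such that $th-M$ is nef and big and $H^0(Y,\phi^*N^*\otimes M)\ne0$.
\end{prop}

Siu's bigness criterion~\cite[Theorem~2.2.15]{L}, which is the case $j=0$ of the following lemma, would lose a factor of the dimension here. Cutting by hyperplanes removes the loss. The lemma is in the spirit of the reverse Khovanskii--Teissier inequality~\cite{JL}, and the count in its proof is a standard estimate for the growth of sets of monomials.

\begin{lem}\label{lem!slice}
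Let $V$ be an irreducible projective variety of dimension $\ell$, with a very ample divisor $\xi$ and an ample $\Q$-divisor $H$, and set $\tau=\xi H^{\ell-1}/H^\ell$. If $0\le j\le\ell-2$ and $t>\ell\tau/(j+1)$, then $tH-\xi$ is big on some irreducible subvariety of dimension $\ell-j$.
\end{lem}

\begin{proof}
After scaling, $H$ is Cartier. Choose general sections $x_0,\dots,x_{j+1}$ of $\xi$. By Bertini's theorem $Z=(x_1=\cdots=x_{j+1}=0)$ is irreducible, and the functions $z_i=x_i/x_0$ form a regular system of parameters of $\cO_{V,Z}$. Trivialise $H$ at the generic point of $Z$, and trivialise $\xi$ by $x_0$.

For $r\gg0$, let $w$ be the largest order of vanishing along $Z$ of a nonzero section of $rH$. The initial forms of the sections of $rH$ span a complex subspace $U\subset\C(Z)[z_1,\dots,z_{j+1}]_{\le w}$ of dimension $h^0(rH)$. The corresponding space for $rH+\xi$ contains $U+\sum z_iU$.

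Homogenise $U$ to degree $w$ with a variable $z_0$. Choose a complex basis for the span of the coefficients that occur, and a monomial order, and so replace $U$ by its set of leading monomials. Give the step from a monomial $z^\nu$ to $z_iz^\nu$ the weight $\nu_i+1$, for $0\le i\le j+1$. The steps leaving a monomial of degree $w$ have total weight $w+j+2$, while those arriving at a monomial of degree $w+1$ have total weight at most $w+1$. Therefore
\[
1+\frac{j+1}{w+1}\ \le\ \frac{h^0(rH+\xi)}{h^0(rH)}\ =\ 1+\frac{\ell\tau}r+O(r^{-2}),
\]
the equality being asymptotic Riemann--Roch. It follows that $w>r/t$ for large $r$.

Take a section $\sigma$ of $rH$ of order $w$. After a linear change of $x_1,\dots,x_{j+1}$, its initial form contains $z_{j+1}^w$. Let $Y=(x_1=\cdots=x_j=0)$. Every component of $Y$ meets $x_{j+1}=0$ in dimension at least $\ell-j-1$, so contains $Z$. As $Y$ is regular at the generic point of $Z$, it is irreducible of dimension $\ell-j$. On the normalisation of $Y_{\mathrm{red}}$ the divisor of $x_{j+1}$ is $Z$, so $\sigma/x_{j+1}^w$ is a nonzero regular section of $rH-w\xi$. Hence $tH-\xi=(t-r/w)H+(rH-w\xi)/w$ is big on $Y$.
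\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop!section}]
Take $V$ as in Lemma~\ref{lem!lower}, and let $\ell=\lfloor n/12\rfloor$. Since $v<13n/12$, inequality~\eqref{eq!slope} gives $q_\ell>1/(13a)$, and in particular $\ell\le v$. Cut $V$ by $v-\ell$ general members of $|\xi|$. The resulting irreducible variety $V'$ has dimension $\ell$, and
\[
\tau:=\frac{\xi h^{\ell-1}\cdot V'}{h^\ell\cdot V'}=\frac1{q_\ell}<13a.
\]
Choose a rational number $t'$ with $2\tau<t'<26a$. For small rational $\epsilon>0$, Lemma~\ref{lem!slice} applies to $H=h+\epsilon\xi$, $j=\lfloor\ell/2\rfloor$ and $t'$, and moreover $t=t'/(1-t'\epsilon)<26a$. So $th-\xi$ is big on a subvariety of $P$ of dimension at least $\ell/2\ge0.041\,n$.

On a resolution of this subvariety, write $th-\xi$ as an ample $\Q$-divisor plus an effective $\Q$-divisor $E$. Let $Y$ be a nonsingular generically finite cover on which $E$ becomes integral, and set $M=\cO_Y(\xi+E)$. Then $th-M$ is nef and big. The tautological quotient gives a nonzero map $\phi^*N\to\cO_Y(\xi)\to M$.
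\end{proof}

\section{Equations of low degree}
\subsection{Sections of the conormal bundle}
We assume the hypotheses of Theorem~\ref{thm!indep}. There is nothing to prove for hypersurfaces, so we take $p\ge c\ge2$. Fix a rational number $s$ and an integer $k$ with
\[
\frac a{610}\le s\le\frac a{600}\qquad\text{and}\qquad15900\rho\le k\le16000\rho.
\]
With $B$ as in Theorem~\ref{thm!van}, we have $2B\le n/60+6p$ and $k(p+1)\le24000\rho p$. Therefore
\begin{equation}\label{eq!const}
ks>26\rho a\qquad\text{and}\qquad k(p+1)+2B\le0.041\,n.
\end{equation}

Let $C$ be the complex of Proposition~\ref{prop!model} for this $k$. For a morphism $\phi\colon Y\to X$, we write $C_Y$ for the pullback of the associated complex of sheaves, with $C_i$ in cohomological degree $-i$. The homology sheaves of $C$ on $X$ are locally free, so those of $C_Y$ are their pullbacks.

\begin{prop}\label{prop!lift}
Let $Y$ be a nonsingular projective variety of dimension $y\ge0.041\,n$, with a morphism $\phi\colon Y\to X$, and let $M$ be a line bundle such that $ksh-M$ is nef and big. Then the natural map
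\[
\HH^{-1}(Y,C_Y\otimes M)\longrightarrow H^0(Y,\phi^*N^*\otimes M)
\]
is an isomorphism.
\end{prop}

\begin{proof}
By the hypercohomology spectral sequence, it is enough to show that $H^i(Y,\phi^*\cH_{w+k-1}\otimes M)=0$ for $w\ge k$ and $i\le w+k-1$. The class $wsh-M$ is nef and big, and $w+k-1<y+w-kc-2B$ by~\eqref{eq!const}. So Proposition~\ref{prop!model}(3) and Theorem~\ref{thm!van} apply.
\end{proof}

The first consequence is that the smallest Chern root forces $X$ to have an equation of low degree.

\begin{cor}\label{cor!degree}
We have $d_1<26a$.
\end{cor}

\begin{proof}
Take $Y$, $M$ and $t$ from Proposition~\ref{prop!section}. Since $t<ks$, Proposition~\ref{prop!lift} gives $\HH^{-1}(Y,C_Y\otimes M)\ne0$. By Proposition~\ref{prop!model}(1), it follows that $H^{i-1}(Y,M-eh)\ne0$ for some $e\ge d_1$ and some $i<k(p+1)\le\dim Y$. If $d_1\ge t$ then $eh-M$ is nef and big, and this contradicts Kawamata--Viehweg vanishing. So $d_1<t<26a$.
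\end{proof}

\subsection{Proofs of the main theorems}
We look at the locus where a minimal generator becomes dependent on the earlier ones. This idea goes back to the use of order ideals by Bruns~\cite{Br} and by Evans and Griffith~\cite{EG}.

\begin{proof}[Proof of Theorem~\ref{thm!indep}]
Regard each $f_i$ as a section of $N^*(d_i)$. Suppose that the theorem fails, and let $l$ be the least index such that $f_1,\dots,f_l$ are dependent at some point. Set $t=d_l$. By Corollary~\ref{cor!degree} and~\eqref{eq!const},
\[
t\le\rho d_1<26\rho a<ks.
\]
The sections $f_1,\dots,f_{l-1}$ span a subbundle $S\cong\bigoplus_{i<l}\cO_X(-d_i)$ of $N^*$. The zero locus of $f_l$ in $(N^*/S)(t)$ is nonempty, so it has a component of dimension at least $n-c$. Let $Y$ be a resolution of this component, and note that $h$ is nef and big on $Y$. On $Y$ we have $f_l=\sum_{i<l}g_if_i$ for some $g_i\in H^0(Y,\cO_Y(t-d_i))$. So the section
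\[
\sigma=e_l-\sum_{i<l}g_ie_i
\]
of the last term of $C_Y(t)$ maps to zero in $H^0(Y,\phi^*N^*(t))$. By Proposition~\ref{prop!lift}, its class in $\HH^{-1}(Y,C_Y(t))$ is zero.

We show directly that this class is not zero. Since $C$ is minimal, the basis elements of degree less than $t$ span a subcomplex. Let $\overline C$ be the quotient. The basis elements of degree $t$ span a subcomplex $C'\subset\overline C$ with zero differential, and $C''=\overline C/C'$ is generated in degrees greater than $t$. The terms of $C''_Y(t)$ are sums of negative powers of $\cO_Y(1)$, and lie in homological degrees less than $\dim Y$. So $\HH^{-2}(Y,C''_Y(t))=0$ by Kawamata--Viehweg vanishing, and
\[
\HH^{-1}(Y,C'_Y(t))\longrightarrow\HH^{-1}(Y,\overline C_Y(t))
\]
is injective. As $C'$ has zero differential, the left-hand side has the direct summand $\bigoplus_{d_i=t}H^0(Y,\cO_Y)\,e_i$. The image of $\sigma$ in $\overline C_Y(t)$ comes from this summand, and its coefficient of $e_l$ is $1$. This is a contradiction.
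\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm!main}]
Apply Theorem~\ref{thm!indep} with $p=c$ and $\rho=d_c/d_1$. The scheme $(f_1=\cdots=f_c=0)$ is nonsingular of dimension $n$ along $X$, so $X$ is a connected component of it. Any other component would have dimension at least $n>c$, and so would meet $X$. Hence this scheme is $X$. The ideal $(f_1,\dots,f_c)$ is a complete intersection, so it is saturated and equals $I$.
\end{proof}

\subsection{Remarks}
\begin{enumerate}
\item The same proof shows that any nonsingular $X$ with $n\ge10^6p\,d_c/d_1$ is a complete intersection, whether or not it is assumed to be arithmetically Cohen--Macaulay. The results of~\S\ref{sec!pos} make no assumption on $p$ or on the $d_i$ at all.

\item We have not tried to optimise the constant, and we do not expect these estimates to reach Hartshorne's value.

\item To remove the factor $d_c/d_1$, one would like to repeat the argument inside the complete intersection given by Theorem~\ref{thm!indep}. The normal bundle of $X$ there is the kernel of $N\to\bigoplus\cO_X(d_i)$. We do not know that this kernel is nef, and both Lemma~\ref{lem!upper} and Theorem~\ref{thm!van} depend on the positivity of $\xi$.
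\end{enumerate}

\end{document}
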